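\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}

\title{Anosov Limits of Cubic Differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A reductive Anosov surface group in $\SL(3,\R)$ preserves a minimal surface in the symmetric space, and this surface carries a holomorphic cubic differential. We prove that, unless the representation is Hitchin, the differential has a square root on the thick part of its flat metric. The cubic differentials that are limits of non-Hitchin Anosov representations are therefore exactly the squares. Over differentials with at most double zeros, we classify the rays of real Higgs bundles that remain Anosov: they lie in the Hitchin section or in the slice of Bronstein and Davalo. Along that slice we compute the asymptotic holonomy. The limit in the building is weakly convex, with star polygons at the zeros. In every rank, a projective Anosov real Higgs bundle over a large $n$-differential with simple zeros is Hitchin.
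\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Non-Abelian Hodge theory describes a reductive representation of a surface group by holomorphic data, and Labourie's Anosov property \cite{L06,GW} selects the representations with good dynamics. It is difficult to pass from one description to the other. Most known results start from a special family of Higgs bundles and show that it is Anosov: this has been done for the Hitchin section \cite{H92,L06} and for several cyclic families \cite{Fi,Zh,BD,BDL}. In this paper we go in the other direction. We ask what the Anosov property imposes on the holomorphic data of an \emph{arbitrary} representation into $\SL(3,\R)$, when those data are large.

Let $\Gamma$ be the fundamental group of a closed oriented surface of genus $g\ge2$. An Anosov representation $\rho:\Gamma\to\SL(3,\R)$ is either Hitchin, or its limit curve is not contractible in $\mathbb{RP}^2$ and determines a spin structure \cite{Ba,BCP}. If $\rho$ is reductive, it preserves a branched minimal surface in the symmetric space \cite{L08,GW}. This gives a Riemann surface $\Sigma$ and a Higgs field $\Phi$ with $\tr\Phi^2=0$, and hence a cubic differential $q=\det\Phi$.

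Among Hitchin representations, every pair $(\Sigma,q)$ occurs exactly once \cite{Lo01,L07}. Loftin, Tamburelli and Wolf \cite{LTW} showed that along a ray of such pairs the holonomy is governed by the flat cone metric $|q|^{2/3}$. Our first result shows that the other Anosov representations are far more constrained. Call a point \emph{$R$-thick} if the closed flat ball of radius $R$ around it is an embedded Euclidean disk.

\begin{thmx}\label{thm:A}
There is a universal constant $C$ with the following property. Let $\rho:\Gamma\to\SL(3,\R)$ be Anosov and not Hitchin, and let $(\Sigma,q)$ come from any $\rho$-equivariant conformal harmonic map. Then there is a square root $K^{3/2}$ of $K^3$ on $\Sigma$, determined by $\rho$, such that on the set of $Cg$-thick points $q$ is the square of a holomorphic section of $K^{3/2}$.

In particular, an Anosov representation is Hitchin as soon as one disk with $Cg$-thick boundary contains an odd number of zeros of $q$, counted with multiplicity.
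\end{thmx}

The statement is uniform. It involves neither the conformal structure nor the Anosov constants, and it assumes no symmetry of the Higgs bundle. A single isolated simple zero forces the whole limit curve to be convex.

Squares do occur. For a spin structure $K^{1/2}$ and $\beta\in H^0(K^{3/2})$, Bronstein and Davalo \cite{BD} proved that
\begin{equation}\label{eq:BD}
E=K^{1/2}\oplus\mathcal O\oplus K^{-1/2},\qquad
\Phi=\begin{pmatrix}0&\beta&0\\0&0&\beta\\1&0&0\end{pmatrix}
\end{equation}
has Anosov holonomy. It is not Hitchin, and $q=\beta^2$. We obtain an exact answer at infinity.

\begin{corx}\label{cor:B}
Let $q$ be a cubic differential of norm one on $\Sigma$. There are non-Hitchin Anosov representations with minimal surfaces $(\Sigma_k,q_k)$ such that $\Sigma_k\to\Sigma$, $\|q_k\|\to\infty$ and $q_k/\|q_k\|\to q$ if and only if every zero of $q$ has even order.
\end{corx}

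Along a ray we can also identify the Higgs bundle.

\begin{thmx}\label{thm:C}
Let $(E,\Phi)$ be a polystable $\SL(3,\R)$-Higgs bundle with $\tr\Phi^2=0$ and $q=\det\Phi\neq0$. Let $\rho_t$ be the holonomy of $(E,t\Phi)$. Suppose that $q$ has a zero of odd order, or that all its zeros are double. The following are equivalent:
\begin{enumerate}
\item $\rho_t$ is Anosov for arbitrarily large $t$;
\item $\rho_t$ is Anosov for all $t>0$;
\item $(E,\Phi)$ lies in the Hitchin section or has the form \eqref{eq:BD}.
\end{enumerate}
\end{thmx}

The rays of the first kind are those of \cite{LTW}, so it remains to describe the rays of the second kind. For a straight segment $c$, let $\nu(c)\in\R^3$ list in non-increasing order the numbers $2\Ree\int_c\phi$, where $\phi$ runs over the cube roots of $q$.

\begin{thmx}\label{thm:D}
Let $(E,\Phi)$ be given by \eqref{eq:BD}, for any $\beta\ne0$. Let $\rho_t$ and $f_t$ be the holonomy and the harmonic map of $(E,t\Phi)$. Let $c$ be a flat geodesic made of straight segments $c_1,\dots,c_l$. If $c$ is closed and represents $\gamma$, the logarithms of the moduli of the eigenvalues of $\rho_t(\gamma)$ are
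\begin{equation}\label{eq:main}
t\sum_{i=1}^l\nu(c_i)+O(1)\qquad\text{as }t\to+\infty.
\end{equation}
If $c$ joins $p$ to $p'$ in $\tilde\Sigma$, then \eqref{eq:main} is the vector-valued distance from $f_t(p)$ to $f_t(p')$. The error terms depend on $c$.
\end{thmx}

Thus the rescaled maps converge to a surface in the asymptotic cone that is weakly convex in the sense of Parreau \cite{P22}. The ray has the same limit in her compactification \cite{P12} as the Hitchin ray with the same cubic differential.

In \cite{LTW}, the leading terms survive at a zero because the local model is a convex polygon \cite{DW}. Here the local model is a \emph{star} polygon, a pentagram at a double zero. The transition coefficients take both signs, and yet they never cancel.

The obstruction behind Theorem~\ref{thm:A} exists in every rank (Theorem~\ref{thm:root}). It gives the following characterization of the Hitchin section.

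\begin{thmx}\label{thm:E}
Let $n\ge3$ and let $q\in H^0(\Sigma,K^n)$ have simple zeros. For $t$ large, every projective Anosov representation into $\SL(n,\R)$ whose Higgs field on $\Sigma$ has characteristic polynomial $\lambda^n-t^nq$ is Hitchin.
\end{thmx}

The main idea is to compute the sign of the top eigenvalue in two ways. For an Anosov representation, that sign is a cohomology class on the unit tangent bundle. This is how Brum, Carvajales and Potrie \cite{BCP} determine the signs in $\SL(3,\R)$; see also Faraco and Rungi \cite{FR}. For loops that follow one root of $q$, the sign is instead the holonomy of an eigenline of $\Phi$. Paths of this kind are standard in WKB analysis \cite{Lo07,KNPS,CL,Mo}. The new step is a recurrence argument, uniform over all flat surfaces of genus $g$, which shows that such loops generate the homology of the thick part of the spectral curve.

The formula \eqref{eq:main}, and the plan of proving it by excluding cancellation at the zeros, are due to \cite{LTW} in the Hitchin case; see also Reid \cite{Re}. We use a symmetry to compute the local transitions, as is customary for Stokes data. The resulting numbers are of the kind found for the radial Toda equations by Guest, Its and Lin \cite{GIL}.

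These results have limits. We do not settle whether the non-Hitchin Anosov representations with a given spin structure form a connected set, a question left open since \cite{Ba} (compare \cite{LLS}). Theorem~\ref{thm:A} is a necessary condition only, and it says nothing when there are no thick points. Theorem~\ref{thm:C} does not treat squares with zeros of higher order.

\medskip
\noindent{\bf Organization.} Section~\ref{sec:back} fixes notation and recalls the estimate we need. Section~\ref{sec:loops} constructs the loops, and Section~\ref{sec:signs} proves Theorem~\ref{thm:A} and Corollary~\ref{cor:B}. Section~\ref{sec:zero} studies the holonomy near a zero. Sections~\ref{sec:asym} and~\ref{sec:rays} prove Theorems~\ref{thm:D} and~\ref{thm:C}, and Section~\ref{sec:rank} proves Theorem~\ref{thm:E}.

\section{Background material}\label{sec:back}

\subsection{Real Higgs bundles}
An $\SL(n,\R)$-Higgs bundle consists of a holomorphic bundle $E$ of rank $n$ with trivial determinant, a nondegenerate holomorphic symmetric form $Q$, and a traceless $Q$-symmetric Higgs field $\Phi$. If it is polystable, it has a harmonic metric $h(v,w)=Q(v,\bar w)$, where the bar is a real structure with real subbundle $V$. With $D$ the Chern connection, $\nabla=D+\Phi+\Phi^*$ is a flat connection on $V$. Its holonomy is $\rho$, and $h$ defines a $\rho$-equivariant harmonic map. Every equivariant harmonic map arises in this way.

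For a path $c$, write $T(c)$ for the parallel transport from the end of $c$ back to its start. Then $T(c_1c_2)=T(c_1)T(c_2)$, and $T(c)$ is conjugate to $\rho(\gamma)$ when $c$ is a loop representing $\gamma$.

Throughout, we assume $\det(\lambda-\Phi)=\lambda^n-q$ with $q\neq0$. For $n=3$ this means that the harmonic map is conformal and $\Phi$ is not nilpotent. Let $Z$ be the zero set of $q$, and let $d$ be the distance to $Z$ in the metric $|q|^{2/n}$. The roots of $q$ form an $n$-sheeted cover
\[
\pi:Y=\{(p,\phi):\ p\notin Z,\ \phi^n=q(p)\}\longrightarrow\Sigma\setminus Z .
\]
The form $\phi$ makes $Y$ a translation surface of finite area. Put $Y_r=\{d\ge r\}\subset Y$. An eigenvector $e$ of $\Phi$ is \emph{normalized} if $Q(e,e)=1$. The normalized eigenvectors form a double cover of $Y$.

We use one analytic result, due to Mochizuki \cite[\S2]{Mo}. Suppose that $q=dw^n$ on a disk $|w|<r$, with $r$ larger than a constant depending on $n$. Then the eigenprojections $P_\phi$ of $\Phi$ satisfy, at the center,
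\begin{equation}\label{eq:Mo}
|P_\phi-P_\phi^*|+|DP_\phi|\le Ce^{-cr},
\end{equation}
where $C,c>0$ depend only on $n$.

\begin{lemma}\label{lem:frame}
There are $r_0,C,c>0$, depending only on $n$, and a real line bundle $\cL\subset\pi^*V$ over $Y_{r_0}$ with the following properties. The $n$ lines over a point of $\Sigma$ are mutually orthogonal. The unit vectors $u_\phi$ of $\cL$ correspond canonically to the normalized eigenvectors $e_\phi$, with $|u_\phi-e_\phi|\le Ce^{-cd}$. In a local frame of such unit vectors,
\[
\nabla u_\phi=2\Ree(\phi)\,u_\phi+Bu_\phi,\qquad |B|\le Ce^{-cd}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:Mo} to the immersed flat disk of radius $d(p)$ around $p$. We have $P_\phi=Q(e_\phi,\cdot)e_\phi$ and $P_\phi^*=\bar P_\phi$, so $e_\phi$ is real up to $O(e^{-cd})$. Since $Q(De_\phi,e_\phi)=0$, we also have $De_\phi=(DP_\phi)e_\phi=O(e^{-cd})$.

Multiply the frame $(\Ree e_\phi)$ by the inverse square root of its Gram matrix, and call the result $(u_\phi)$. This operation commutes with permutations and sign changes, and it preserves both estimates. Finally, $\Phi+\Phi^*=\sum_\phi2\Ree(\phi P_\phi)$.
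\end{proof}

Let $c$ be a straight segment in $\{d\ge r_0\}$, and let $\Lambda(c)$ be the largest of the numbers $2\Ree\int_c\phi$. In the frame $(u_\phi)$, Gronwall's inequality gives
\begin{equation}\label{eq:Gron}
\Big\|e^{-\Lambda(c)}T(c)-\diag\big(e^{2\Ree\int_c\phi-\Lambda(c)}\big)\Big\|\le\exp\Big(\int_c|B|\Big)-1 .
\end{equation}

\subsection{Anosov representations}
Let $\rho:\Gamma\to\SL(n,\R)$ be projective Anosov; for $n=3$ this is the only Anosov property. Then $\rho(\gamma)$ is proximal for every $\gamma\ne1$. There is also a continuous equivariant map $\xi:\partial\Gamma\to\mathbb{RP}^{n-1}$ sending the attracting point of $\gamma$ to the top eigenline of $\rho(\gamma)$ \cite{L06,GW}.

The hyperbolic metric identifies the bundle of directions $T^1\Sigma$ with $(\tilde\Sigma\times\partial\Gamma)/\Gamma$. So $\xi$ defines a real line bundle $\cE$ on $T^1\Sigma$. Put $\sigma_\rho=w_1(\cE)\in H^1(T^1\Sigma,\Z/2)$. If $\gamma'$ is the tangent lift of the closed hyperbolic geodesic of $\gamma$, then
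\begin{equation}\label{eq:sign}
\text{the top eigenvalue of }\rho(\gamma)\text{ has sign }(-1)^{\sigma_\rho(\gamma')}.
\end{equation}

Let $\epsilon_\rho\in\Z/2$ be the value of $\sigma_\rho$ on a fiber, that is, the homology class of the limit curve. For Hitchin representations $\epsilon_\rho=n-1$, as one sees on the Veronese curve. For $n=3$ the converse holds: $\epsilon_\rho=0$ if and only if $\rho$ is Hitchin (\cite[\S6]{Ba}, \cite[Theorem 4.5]{BCP}).

\subsection{Cyclic bundles of rank three}
These are the Higgs bundles
\begin{equation}\label{eq:cyc}
E=L\oplus\mathcal O\oplus L^{-1},\qquad
\Phi=\begin{pmatrix}0&\beta&0\\0&0&\beta\\ \alpha&0&0\end{pmatrix},\qquad q=\alpha\beta^2,
\end{equation}
with $Q$ antidiagonal, $\alpha\in H^0(L^{-2}K)$ and $\beta\in H^0(LK)$. The Hitchin section is the case $\beta=1$, and \eqref{eq:BD} is the case $\alpha=1$.

The cyclic bundles we meet are stable. By uniqueness, their harmonic metric is invariant under $\diag(\omega,1,\omega^{-1})$, where $\omega=e^{2\pi i/3}$. It is therefore locally $\diag(e^{-u},1,e^{u})$, with
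\begin{equation}\label{eq:Toda}
u_{z\bar z}=|\alpha|^2e^{2u}-|\beta|^2e^{-u}.
\end{equation}
There is a normalized eigenvector defined on all of $Y$, namely
\begin{equation}\label{eq:eig}
e_\phi=\tfrac1{\sqrt3}\,(\beta/\phi,\ 1,\ \phi/\beta).
\end{equation}
For cyclic bundles, $u_\phi$ always denotes the corresponding unit vector.

\section{Admissible loops}\label{sec:loops}

Put $\varepsilon=1/n$ and $\delta=2\cos\varepsilon-2\cos(2\pi/n-\varepsilon)>0$. Fix $r\ge r_0$, depending only on $n$, such that $|B|<\delta/4$ on $Y_r$. A piecewise straight path $c$ in $Y_r$ is \emph{admissible} if $|\arg\phi(\dot c)|\le\varepsilon$ everywhere.

\begin{lemma}\label{lem:cone}
Let $c$ be an admissible loop, and let $\gamma$ be the class of $\pi\circ c$. Then $\rho(\gamma)$ is proximal, and its top eigenvalue has sign $(-1)^{w_1(\cL)(c)}$.
\end{lemma}

\begin{proof}
Follow a unit vector $u$ of $\cL$ continuously along $c$. Write a parallel section as $v_0u+v'$ with $v'\perp u$, and move backwards along $c$ at unit speed. By Lemma~\ref{lem:frame}, whenever $|v'|=v_0>0$, the derivative of $\log(v_0/|v'|)$ is at least $\delta-4|B|>0$. So the cone $\{|v'|\le v_0\}$ is carried into its own interior.

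After one turn, $u$ is multiplied by $s=(-1)^{w_1(\cL)(c)}$. Hence $s\,T(c)$ maps a properly convex cone into its interior, and the Perron--Frobenius theorem applies.
\end{proof}

Define $j:Y\to T^1\Sigma$ by sending $(p,\phi)$ to the direction at $p$ on which $\phi$ is positive.

\begin{lemma}\label{lem:reg}
With $c$ and $\gamma$ as above, $j\circ c$ is freely homotopic to $\gamma'$.
\end{lemma}

\begin{proof}
Round the corners of $c$. Then $j\circ c$ is homotopic to the tangent lift of $\pi\circ c$.

Let $\tilde c$ be a bi-infinite lift of $\pi\circ c$ to $\tilde\Sigma$. If $\tilde c$ met itself, a subarc would bound an embedded disk. All cone angles exceed $2\pi$, so by Gauss--Bonnet the boundary of this disk would turn by at least $2\pi$. But the subarc turns by the change in $\arg\phi(\dot c)$, which is at most $2\varepsilon$, and the corner adds at most $\pi$. Hence $\tilde c$ is embedded.

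It follows that $\tilde c$ projects to a simple essential curve in the annulus $\tilde\Sigma/\langle\gamma\rangle$. Such a curve is isotopic to the core geodesic, and the isotopy gives the required homotopy.
\end{proof}

We now show that admissible loops are abundant. Put
\[
R=40\,n^2(n+1)\,r\,g,
\]
and let $Y^{\rm th}\subset Y$ be the preimage of the set of $R$-thick points.

\begin{prop}\label{prop:gen}
Any two points in one component of $Y^{\rm th}$ are joined by an admissible path. Every loop in $Y^{\rm th}$ is homologous in $Y_r$ to an integer combination of admissible loops.
\end{prop}

\begin{proof}
The cone angles at the zeros of $q$ add up to $2\pi(\#Z+2g-2)\le4\pi(n+1)(g-1)$. Each point with $d=r$ is the endpoint of a straight segment of length $r$ issuing from a zero. So $\{d=r\}\subset Y$ lies in a finite union of circular arcs of total length at most
\[
A=4\pi n(n+1)(g-1)r .
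\]

Fix $y\in Y^{\rm th}$, let $w=\int_y\phi$, and put $H=\varepsilon R/5$, so that $2H>A$. The box
\[
\{|\Ree w|\le R/2,\ |\operatorname{Im}w|\le H\}
\]
is embedded in $Y_r$. The horizontal flow on $Y$ is defined for all time almost everywhere, and it preserves a finite area. So almost every trajectory that leaves the box through its right side comes back, and it does so through the left side.

These return arcs are pairwise disjoint, and their total transverse measure is $2H$. Those that leave $Y_r$ cross $\{d=r\}$. Being disjoint, they have transverse measure at most $A$. Since $2H>A$, some return arc $a_y$ stays in $Y_r$.

Let $y'$ lie in the square $\{|\Ree w|,|\operatorname{Im}w|\le H\}$. Go straight from $y$ to the start of $a_y$, follow $a_y$, and then go straight to $y'$. The two segments have slope at most $2H/(R/2-H)\le\varepsilon$, so this is an admissible path $c(y,y')$. It is homotopic in $Y_r$ to the admissible loop $c(y,y)$ followed by the segment $[y,y']$.

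Now cut a path $b$ in $Y^{\rm th}$ at points $y_0,\dots,y_m$, so that each piece lies in the square centered at its initial point. The concatenation of the paths $c(y_i,y_{i+1})$ is admissible and has the same endpoints as $b$. If $b$ is closed, this concatenation is homologous to $b+\sum_{i<m}c(y_i,y_i)$.
\end{proof}

\section{Signs of eigenvalues and square roots}\label{sec:signs}

\begin{thm}\label{thm:class}
If $\rho$ is projective Anosov, then $w_1(\cL)=j^*\sigma_\rho$ on $Y^{\rm th}$.
\end{thm}

\begin{proof}
Both classes are defined on $Y_r$. They agree on admissible loops, by Lemmas~\ref{lem:cone} and~\ref{lem:reg} and by \eqref{eq:sign}. Apply Proposition~\ref{prop:gen}.
\end{proof}

To descend to $\Sigma$, let $\mu:T^1\Sigma\to P$ be the quotient by the rotation of order $n$. We identify $P$ with the circle bundle of $K^n$, so that the class of the directions on which $q$ is positive becomes the section $s=q/|q|$. Then $Y$ is the pullback of the cover $\mu$ by $s$, and $\mu\circ j=s\circ\pi$. Consider the real line bundle
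\[
\cD=\det(\mu_*\cE)\quad\text{on }P .
\]

\begin{thm}\label{thm:root}
Let $\rho:\Gamma\to\SL(n,\R)$ be projective Anosov, and suppose $\det(\lambda-\Phi)=\lambda^n-q$. Then $s^*\cD$ is trivial on the $R$-thick set. If moreover $\epsilon_\rho\ne n-1$ in $\Z/2$, then $\cD$ defines a square root of $K^n$ on $\Sigma$, and on the $R$-thick set $q$ is the square of a holomorphic section of it.
\end{thm}

\begin{proof}
On the thick set, Theorem~\ref{thm:class} gives
\[
s^*\mu_*\cE=\pi_*j^*\cE\cong\pi_*\cL=V .
\]
Since $\det V$ is trivial, so is $s^*\cD$.

Around a fiber of $P$, the monodromy of $\mu_*\cE$ is a signed cyclic permutation of $n$ lines, and the product of the signs is $(-1)^{\epsilon_\rho}$. Its determinant is $(-1)^{n-1+\epsilon_\rho}$.

If $\epsilon_\rho\ne n-1$, the orientation cover of $\cD$ is therefore connected on each fiber of $P$. Such a cover is the circle bundle of a square root of $K^n$. Triviality of $s^*\cD$ says that $s$ lifts to it. So $q$ has a continuous square root on the thick set, and this root is holomorphic.
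\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $q=0$ there are no thick points. Otherwise apply Theorem~\ref{thm:root} with $n=3$ and $\epsilon_\rho=1$. For the last assertion, a square has even winding number along the boundary of a disk.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Take a small circle around a zero of $q$ of order $m$. For large $k$ it is $Cg$-thick for $q_k$, and it encloses $m$ zeros of $q_k$. By Theorem~\ref{thm:A}, $m$ is even.

Conversely, suppose the divisor of $q$ is even. Half of it defines a square root $K^{3/2}$ of $K^3$ and a section $\beta$ with $\beta^2=q$. Use \eqref{eq:BD} with $k\beta$ in place of $\beta$.
\end{proof}

\begin{rmk}
We used the Anosov property only through \eqref{eq:sign}, and only for proximal elements. That identity passes to limits. So Theorem~\ref{thm:A} also holds for limits of non-Hitchin Anosov representations.
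\end{rmk}

\section{Holonomy near a zero}\label{sec:zero}

In this section and the next, $(E,\Phi)$ is a stable cyclic bundle as in \eqref{eq:cyc}. Fix a point of $\Sigma$ where $\alpha$ and $\beta$ vanish to orders $k$ and $m$. We allow $k=m=0$. Put
\[
N=k+2m+3,\qquad\psi=\frac{2\pi(m+1)}N\in(0,\pi).
\]
The cone angle at this point is $2\pi N/3$.

Choose a coordinate in which $q=z^{N-3}dz^3$, rescale it by $t^{3/N}$, and choose a suitable frame of $L$. Near the point, $(E,t\Phi)$ then becomes the \emph{model} $\alpha=z^kdz$, $\beta=z^mdz$, on a disk that exhausts $\C$ as $t\to+\infty$. Let $u_t$ be the corresponding solution of \eqref{eq:Toda}.

\begin{lemma}\label{lem:conv}
The functions $u_t$ converge smoothly on compact sets to a radial solution of \eqref{eq:Toda}.
\end{lemma}

\begin{proof}
By \eqref{eq:eig}, $|e_\phi|^2=\frac13(1+2\cosh w_t)$, where $w_t=u_t-\frac23\log|\beta/\alpha|$. By Lemma~\ref{lem:frame}, for large $t$ we have $|w_t|\le\eta(\varrho)$ on the circle of flat radius $\varrho$, with $\eta(\varrho)\to0$ as $\varrho\to\infty$.

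The right side of \eqref{eq:Toda} is increasing in $u$. By the maximum principle, for large $t$ and $t'$, the function $u_t$ differs from any rotation of $u_{t'}$ by at most $2\eta(\varrho)$ inside that circle. This gives locally uniform convergence to a radial function. Elliptic regularity gives smooth convergence.
\end{proof}

We now work in the model, with the limiting metric. Let $|p|$ and $\theta\in\R/\frac{2\pi N}3\Z$ be flat polar coordinates. Number the roots $\phi_b$ so that
\[
\int_0^p\phi_b=|p|\,e^{i(\theta-2\pi b/3)},
\]
and write $u_b=u_{\phi_b}$, with dual frame $u_b^*$. We use two families of closed sectors:
\[
S_b=\Big\{\big|\theta-\tfrac{2\pi b}3\big|\le\tfrac\pi3\Big\},\qquad
S'_a=\Big\{\tfrac{2\pi a}3\le\theta\le\tfrac{2\pi(a+1)}3\Big\}.
\]
Among the three roots, $\Ree\int_0^p\phi_b$ is largest on $S_b$, and $\Ree\int_0^p\phi_{a+2}$ is smallest on $S'_a$. Using the flat connection to identify all fibers with the fiber at $0$, put
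\[
x_b(p)=e^{-2\Ree\int_0^p\phi_b}\,u_b(p),\qquad
\ell_a(p)=e^{2\Ree\int_0^p\phi_{a+2}}\,u_{a+2}^*(p).
\]

\begin{prop}\label{prop:kappa}
The limits $x_b=\lim x_b(p)$ and $\ell_a=\lim\ell_a(p)$ exist as $p\to\infty$ in $S_b$ and in $S'_a$ respectively. They satisfy $\ell_a(x_b)=\kappa(b-a)$, where
\[
\kappa(i)=\frac{\sin(i\psi/2)\,\sin((i-1)\psi/2)}{\sin\psi\,\sin(\psi/2)}\qquad(i\in\Z).
\]
\end{prop}

\begin{proof}
Apply \eqref{eq:Gron} along rays. For $p\in S_b$, the transport from $p$ to $0$ has norm at most $Ce^{2\Ree\int_0^p\phi_b}$. By Lemma~\ref{lem:frame}, the differential of $x_b(p)$ is then $O(e^{-c|p|})$ on $S_b$. Integrating along rays and circles shows that the limit exists. The same argument applies to $\ell_a(p)$ on $S'_a$.

The sector $S'_a$ meets $S_a$ and $S_{a+1}$, and $u_{a+2}^*$ vanishes on $u_a$ and $u_{a+1}$. Evaluating at common points gives $\ell_a(x_a)=\ell_a(x_{a+1})=0$.

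Next take $p\in S'_a$ and $p'\in S_{a+2}$ at radius $\varrho$, with angles $2\pi(a+1)/3$ and $2\pi(a+1)/3+\pi/3$. The segment from $p$ to $p'$ has length $\varrho$ and stays at distance at least $\varrho/2$ from $0$. The root $\phi_{a+2}$ is positive on it. By \eqref{eq:Gron},
\[
\ell_a(p)\big(x_{a+2}(p')\big)=1+O(\varrho e^{-c\varrho/2}),
\]
so $\ell_a(x_{a+2})=1$.

Finally, the rotation $z\mapsto e^{2\pi i/N}z$ lifts to $E$ by $G=\diag(e^{i\psi},1,e^{-i\psi})$. This lift preserves $\Phi$, $Q$ and the radial metric. By \eqref{eq:eig} it takes $u_b$ to $u_{b+1}$. Hence $x_{b+1}=Gx_b$ and $\ell_{a+1}=\ell_aG^{-1}$, and so $\ell_a(x_b)=\ell_0(G^{b-a}x_0)$.

As a function of the integer $b-a$, this is a linear combination of the powers of $1$, $e^{i\psi}$ and $e^{-i\psi}$. Such a combination is determined by its values $0,0,1$ at $0,1,2$. The function $\kappa$ is a combination of the same kind with the same three values.
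\end{proof}

The points $[x_b]$ form a regular polygon, each vertex obtained from the previous one by a rotation through $\psi$. In the Hitchin case $\psi=2\pi/N$, and this is the convex polygon of \cite{DW}. For \eqref{eq:BD}, $N$ is odd and $\psi=\pi-\pi/N$, which gives a star polygon when $N\ge5$.

\begin{lemma}\label{lem:star}
If $k=0$, then $\kappa(1)=\kappa(N)=0$, and $(-1)^i\kappa(i)>0$ for $2\le i\le N-1$.
\end{lemma}

\begin{proof}
Put $\tau=\pi/(2N)$, so that $\psi/2=\pi/2-\tau$. The denominator of $\kappa$ is positive. The numerator equals $\sin(i\tau)\cos((i-1)\tau)$ for even $i$, and $-\cos(i\tau)\sin((i-1)\tau)$ for odd $i$.
\end{proof}

\section{Asymptotic holonomy}\label{sec:asym}

Let $T_t$ denote the transport for $(E,t\Phi)$. Let $c$ be a straight segment with no zero in its interior. Call a root $\phi$ \emph{dominant} on $c$ if $2\Ree\int_c\phi=\Lambda(c)$. There is either one dominant root or a tie between two.

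Suppose $c$ leaves its initial point in direction $\theta$. Its dominant roots are the $\phi_b$ with $\theta\in S_b$, and we write $x_\phi$ for the corresponding vectors of the model at that point. Suppose that, seen from its endpoint, $c$ lies in direction $\theta'$. There the dominant roots are the $\phi_{a+2}$ with $\theta'\in S'_a$, and we write $\ell_\phi=\ell_a$. We identify the fibers at both ends with those of the models. By Lemma~\ref{lem:conv}, these identifications are asymptotically isometric.

\begin{lemma}\label{lem:seg}
As $t\to+\infty$,
\[
e^{-t\Lambda(c)}T_t(c)\longrightarrow\sum_{\phi\ \mathrm{dominant}}x_\phi\otimes\ell_\phi .
\]
\end{lemma}

\begin{proof}
Measure lengths with $t^3q$, and cut $c$ at the points $p$ and $p'$ lying at distance $\varrho$ from its two ends. On the middle piece, $d$ is at least a fixed multiple of the distance to the nearer end of $c$. So $\int|B|\le Ce^{-c'\varrho}$ there, with constants independent of $t$ and $\varrho$. By \eqref{eq:Gron}, the normalized transport along the middle piece is
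\[
\sum_{\phi\ \mathrm{dominant}}u_\phi(p)\otimes u_\phi^*(p')+O(e^{-c'\varrho})+o(1)\qquad(t\to+\infty).
\]

By Lemma~\ref{lem:conv}, the normalized transports along the two end pieces converge to those of the models. By \eqref{eq:Gron}, the latter are bounded independently of $\varrho$. So the product of the three pieces is
\[
\sum_{\phi\ \mathrm{dominant}}x_\phi(p)\otimes\ell_\phi(p')+O(e^{-c'\varrho})+o(1).
\]
Let $\varrho\to\infty$ and apply Proposition~\ref{prop:kappa}.
\end{proof}

Now let $c=c_1\cdots c_l$ be any broken line whose segments have no interior zeros, and put $\Lambda=\sum_i\Lambda(c_i)$. Multiplying the limits gives
\begin{equation}\label{eq:prod}
e^{-t\Lambda}T_t(c)\longrightarrow
M=\sum_{\varphi_1,\dots,\varphi_l}\Big(\prod_{i=1}^{l-1}\ell_{\varphi_i}(x_{\varphi_{i+1}})\Big)\,x_{\varphi_1}\otimes\ell_{\varphi_l},
\end{equation}
where $\varphi_i$ runs over the dominant roots of $c_i$. Each factor is a value $\kappa(b-a)$ for the model at the corresponding vertex.

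\begin{proof}[Proof of Theorem~\ref{thm:D}]
At a vertex of the geodesic $c$, let $\theta'$ be the direction of the incoming segment and $\theta$ that of the outgoing one. Since $c$ is geodesic, we may choose real representatives with
\[
\pi\le\theta-\theta'\le\tfrac{2\pi N}3-\pi .
\]
If $\theta'\in S'_a$ and $\theta\in S_b$, then
\[
\tfrac{2\pi}3(b-a)-\pi\le\theta-\theta'\le\tfrac{2\pi}3(b-a)+\tfrac\pi3 .
\]
Hence $1\le b-a\le N$. By Lemma~\ref{lem:star}, the factor at this vertex is zero or has sign $(-1)^{b-a}$.

\emph{There is no cancellation.} Change the choice of root on a segment with a tie. This changes $b$ by $\pm1$ at its initial vertex and $a$ by $\pm1$ at its final vertex, so the parity of $\sum(b-a)$ is unchanged. If $c$ is closed, all nonzero terms of $\tr M$ therefore have the same sign. If $c$ is an arc, the same holds for the terms of each coefficient of $x_{\varphi_1}\otimes\ell_{\varphi_l}$ in \eqref{eq:prod}.

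\emph{Some term is nonzero.} Turn all directions counterclockwise by the same tiny angle, and on each segment choose the root that is dominant for the turned direction. The differences $\theta-\theta'$ do not change, and the turned directions lie in the interiors of their sectors. The second pair of inequalities above becomes strict, so $2\le b-a\le N-1$ at every vertex. By Lemma~\ref{lem:star}, this term is nonzero.

If $c$ is closed, we conclude that $\tr M\ne0$. Then $M$ has positive spectral radius, and the logarithm of the spectral radius of $\rho_t(\gamma)$ is $t\Lambda+O(1)$.

If $c$ is an arc, the vectors $x_{\varphi_1}$ are linearly independent. Indeed there are at most two of them, they are consecutive, and $\kappa(1)=0$, $\kappa(2)=1$. The same is true of the covectors $\ell_{\varphi_l}$. So $M\ne0$, and $\log\|T_t(c)\|=t\Lambda+O(1)$.

This is the first coordinate of \eqref{eq:main} in both cases. Reversing $c$ gives the third coordinate. The three coordinates add up to zero, which gives the second.
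\end{proof}

In the Hitchin case $\kappa(i)>0$ for $2\le i\le N-1$, and the same proof recovers the formula of \cite{LTW}. In both cases the rescaled vector-valued distance is additive along flat geodesics in the limit, which is the weak convexity mentioned in the introduction.

\section{Classification of Anosov rays}\label{sec:rays}

We prove Theorem~\ref{thm:C}. The implication (3)$\Rightarrow$(2) is due to \cite{L06} and \cite{BD}, and (2)$\Rightarrow$(1) is trivial.

Assume (1). If some $\rho_t$ is Hitchin, then $(E,\Phi)$ lies in the Hitchin section \cite{H92}. So assume that none is. Choose a sequence $t\to+\infty$ along which $\rho_t$ is Anosov and $\sigma=\sigma_{\rho_t}$ is constant. The thick sets of $t^3q$ exhaust $\Sigma\setminus Z$. By Theorem~\ref{thm:A}, $q$ has no zero of odd order, so all its zeros are double.

\begin{lemma}\label{lem:cyclic}
The Higgs bundle $(E,\Phi)$ is cyclic.
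\end{lemma}

\begin{proof}
The bundle $\mu^*\mu_*\cE$ is the sum of the pullbacks of $\cE$ by three rotations, so $\mu^*w_1(\cD)=3\sigma=\sigma$. By Theorems~\ref{thm:class} and~\ref{thm:root},
\[
w_1(\cL)=j^*\sigma=\pi^*s^*w_1(\cD)=0
\]
on the thick part of $Y$. The double cover of normalized eigenvectors does not depend on $t$, so it is trivial on all of $Y$.

Choose a section $e_\phi$ of this cover, and define $F$ on $E|_{\Sigma\setminus Z}$ by $Fe_\phi=e_{\omega\phi}$. This is a holomorphic orthogonal automorphism of order three, and $F\Phi F^{-1}=\omega^{-1}\Phi$. We show that it extends over each zero.

Write $q=z^2dz^3$ near the zero, and parametrize $Y$ by $z=\zeta^3$, $\phi=\zeta^2dz$. The section $e_\phi$ is meromorphic in $\zeta$. The map $v\mapsto Q(v,e_\phi)$ identifies the stalk of $E$ with a finitely generated module $I$ of meromorphic germs over the ring $A=\C\{\zeta^2,\zeta^3\}$. Under this identification $F$ becomes $\zeta\mapsto\omega\zeta$, and $Q$ becomes the trace form $\sum_{\zeta^3=z}f(\zeta)f'(\zeta)$. The module $I$ is self-dual for this form.

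Let $f\in I$ have minimal order, so that $fA\subset I\subset f\,\C\{\zeta\}$. Since $A$ has codimension one in $\C\{\zeta\}$, one of these inclusions is an equality. A check on monomials shows that the dual of $\C\{\zeta\}$ is $\zeta^{-2}\C\{\zeta\}$ and the dual of $A$ is $\zeta^{-4}A$.

If $I=f\,\C\{\zeta\}$, self-duality gives $I=\zeta^{-1}\C\{\zeta\}$. If $I=fA$, it says that $(\zeta^2f)^2$ is a unit of $A$. Then $\zeta^2f$ has a nonzero constant term and no linear term, so $I=\zeta^{-2}A$. Both modules are invariant under $\zeta\mapsto\omega\zeta$, and so $F$ extends.

The eigenbundles of $F$ now split $E$ into three lines. The form $Q$ pairs two of them, and the third is $\det E=\mathcal O$. Since $\Phi$ permutes them cyclically and is symmetric, it has the form \eqref{eq:cyc}.
\end{proof}

The monodromy of $Y$ around a double zero has order three. Hence $Y$ is connected and $(E,\Phi)$ is stable. At each zero, the orders $(k,m)$ of $(\alpha,\beta)$ are $(2,0)$ or $(0,1)$. It remains to exclude $(2,0)$, since then $\alpha$ has no zeros and the bundle has the form \eqref{eq:BD}.

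Let $\rho'_t$ be the ray \eqref{eq:BD} with the same cubic differential $q$, and let $\sigma'$ be its class. By \eqref{eq:eig} and Theorem~\ref{thm:class}, $j^*\sigma=j^*\sigma'=0$. Neither ray is Hitchin, so $\sigma$ and $\sigma'$ agree on the fiber. Their difference is thus pulled back from a class in $H^1(\Sigma,\Z/2)$ that vanishes on $Y$. Since $\pi$ has odd degree, this class is zero. By \eqref{eq:sign}, the top eigenvalues of $\rho_t(\gamma)$ and $\rho'_t(\gamma)$ have the same sign for every $\gamma\ne1$.

Suppose that $z_0$ is a zero of type $(2,0)$, so $N=5$. We build a loop at $z_0$. It leaves along a short segment in the central direction of $S_3$, with dominant root $\phi_3$. It returns along a short segment in the central direction of $S'_0$, with dominant root $\phi_2$. With these roots, the outer ends of the two segments are points of $Y$. They lie in one component of the thick part of $t_0^3q$ when $t_0$ is large. Join them by an admissible path, using Proposition~\ref{prop:gen}, and let $\gamma$ be the class of the resulting loop.

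Every segment of this loop has a single dominant root, and that root continues through each vertex other than $z_0$. Those vertices have $N=3$ and contribute $\kappa(2)=1$. So for both rays the limit in \eqref{eq:prod} is $x_3\otimes\ell_0$. Its nonzero eigenvalue is $\kappa(3)=1+2\cos\psi$, which equals
\[
1+2\cos\tfrac{2\pi}5>0\quad\text{for }\rho_t,\qquad
1+2\cos\tfrac{4\pi}5<0\quad\text{for }\rho'_t .
\]
For large $t$, the top eigenvalues of $\rho_t(\gamma)$ and $\rho'_t(\gamma)$ therefore have opposite signs. This contradiction proves Theorem~\ref{thm:C}.\qed

\section{Epilogue: higher rank}\label{sec:rank}

We close with the proof of Theorem~\ref{thm:E}. Since $q$ has simple zeros, $Y$ compactifies to a smooth connected spectral curve $\bar Y$, totally ramified over each zero.

Recall the spectral description of the real Higgs bundles in this fiber \cite{H92,H16}. Each is the direct image of a line bundle $\mathcal N$ on $\bar Y$, and $Q$ corresponds to an isomorphism $\mathcal N^2\cong K_{\bar Y}\otimes\pi^*K^{-1}$. The latter bundle has a canonical section $d\pi$, and the normalized eigenvectors over $Y$ are the square roots of that section. So any two real Higgs bundles in the fiber differ by a class $\eta\in H^1(\bar Y,\Z/2)$. The restriction of $\eta$ to $Y$ is the difference of their classes $w_1(\cL)$.

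Let $\rho$ be as in the theorem. Let $\rho_H$ be the Hitchin representation in the same fiber, which is projective Anosov by \cite{L06}, and let $\eta$ be the class relating the two. Fix small disjoint disks around the zeros. For large $t$, their complement is $R$-thick.

The differential $q$ has no square root along the boundary of such a disk. By Theorem~\ref{thm:root}, $\epsilon_\rho=n-1=\epsilon_{\rho_H}$. Hence $\sigma_\rho-\sigma_{\rho_H}$ is pulled back from a class $b\in H^1(\Sigma,\Z/2)$. By Theorem~\ref{thm:class}, $\eta=\pi^*b$ over the complement of the disks.

The preimage of each disk in $\bar Y$ is again a disk, so $\eta=\pi^*b$ on all of $\bar Y$. The Higgs bundle of $\rho$ is therefore that of $\rho_H$ tensored with the line bundle $b$ of order two. Thus $\rho$ is conjugate to $\rho_H$ twisted by a sign character, and it is Hitchin.\qed

\end{document}
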